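# The sign of det(1−A) and the classification of simple Leavitt path ∗-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the purely infinite simple Leavitt path algebras of finite graphs up to ∗-isomorphism, over every field with involution of characteristic not 2. The complete invariant is the pointed $K_0$-group together with $\det(1-A)$. In particular, $L_2$ and its Cuntz splice $L_{2-}$ are not ∗-isomorphic over $\mathbb C$, although their $C^*$-completions are isomorphic. Over any field, we show that a Morita equivalence between $L_2$ and $L_{2-}$ would disprove the Cartan determinant conjecture. The main tool is a secondary invariant of noncommutative motives. We also prove that $L_2\otimes L_2$ does not embed in $L_2$.

## 1. Introduction

Let $k$ be a field and $E$ a finite graph with adjacency matrix $A_E$. The Leavitt path algebra $L(E)$ is the path algebra of the double of $E$ modulo the relations
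$$e^*f=\delta_{e,f}\,r(e),\qquad v=\sum_{s(e)=v}ee^*\quad(v\text{ not a sink}).$$
An involution of $k$, possibly trivial, extends to an involution of $L(E)$ exchanging $e$ and $e^*$. Put
$$d(E)=\det(1-A_E).$$

Suppose $E$ has no sinks or sources. Extending [ABC], Tabuada [T1] showed that every $\mathbb A^1$-homotopy invariant of $L(E)$ is the cone of the matrix $1-A_E^t$. These invariants therefore depend only on $K_0(L(E))=\operatorname{coker}(1-A_E^t)$. This group determines $|d(E)|$ but not the sign of $d(E)$.

Whether the algebra remembers the sign is the central classification problem of the subject. The *algebraic Kirchberg–Phillips question* [AALP, CH] asks whether $(K_0,[1])$ classifies the purely infinite simple algebras $L(E)$. The test case is the pair $L_2$, $L_{2-}$ given by the matrices
$$(2),\qquad\begin{pmatrix}2&1&0\\1&1&1\\0&1&1\end{pmatrix}.$$
Both have $K_0=0$, while $d=-1$ and $d=+1$ respectively.

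**Previous results.**

- Abrams, Louly, Pardo and Smith [ALPS] proved that $(K_0,[1],d)$ is sufficient for isomorphism, and $(K_0,d)$ for Morita equivalence.
- The sign is invisible to the $C^*$-completion (Rørdam [R]) and to polynomial homotopy equivalence (Cortiñas–Montero [CM]).
- It is an invariant of the graph groupoid (Matsumoto–Matui [MM]).
- Johansen and Sørensen [JS] deduced that $L_2$ and $L_{2-}$ are not ∗-isomorphic over $\mathbb Z$, and Carlsen [Ca] extended their method to all graphs. The method needs all projections to be diagonal, which fails as soon as 2 is invertible.
- Bilich and Dor-On [BD] recently solved the graded problem: graded Morita equivalence is strong shift equivalence.

To my knowledge, over a field the sign was known to be preserved only by isomorphisms that respect a diagonal or a grading. Our main theorem assumes neither.

**Theorem A.** *Let $k$ be a field with involution, of characteristic not 2. Let $E,F$ be finite graphs with $L(E)$ and $L(F)$ purely infinite simple. The following are equivalent.*

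1. *$L(E)\cong L(F)$ as ∗-algebras over $k$.*
2. *$(K_0(L(E)),[1])\cong(K_0(L(F)),[1])$ and $d(E)=d(F)$.*
3. *The graph groupoids $\mathcal G_E$ and $\mathcal G_F$ are isomorphic.*

*In particular, $L_2$ and $L_{2-}$ are not ∗-isomorphic.*

The new implication is (1)⇒(2). It answers the involutive form of the algebraic Kirchberg–Phillips question in the negative.

A finite-dimensional algebra $B$ of finite global dimension has Cartan determinant $\det C_B=\pm1$. The *Cartan determinant conjecture* says that the sign is always $+$.

**Theorem B.** *Let $k$ be any field and let $E,F$ be as above. If $L(E)$ and $L(F)$ are Morita equivalent over $k$, then there is a finite-dimensional $\bar k$-algebra $B$ of finite global dimension with*
$$d(F)=\det C_B\cdot d(E).$$

So the Cartan determinant conjecture implies that the invariants of [ALPS] are complete, with no reference to involutions. The conjecture is known for several classes, including algebras of global dimension two [Z], positively graded algebras [W], cellular algebras [KX] and representation-finite algebras [En]. It is open in general [LSZ]. Our method gives a further case.

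**Theorem C.** *Let $B$ be a finite-dimensional algebra of finite global dimension over an algebraically closed field of characteristic not 2. If $B$ is derived equivalent to $B^{\rm op}$, then $\det C_B=1$.*

Finally, Ara and Cortiñas [AC] asked whether there is a unital homomorphism $L_2\otimes L_2\to L_2$. Brownlowe and Sørensen [BS] excluded unital ∗-embeddings over $\mathbb Z$.

**Theorem D.** *Over any field, if $C$ is a unital algebra and $L_2\otimes C$ embeds in $L_2$, then $\dim C<\infty$. In particular, every homomorphism $L_2\otimes L_2\to L_2$ is zero.*

We do not settle the Kirchberg–Phillips question without involution unconditionally, and Theorem A does not cover characteristic 2.

**Outline.** We regard $L(E)$ as a punctured line with two ends, which are filled in by the path algebra and by the ghost path algebra. Section 3 shows that the ends do not depend on the graph. Section 4 constructs a common resolution of two fillings of one end, which produces the algebra $B$. Section 5 glues this resolution to its adjoint, giving a smooth proper category with two semiorthogonal decompositions. We compare them using an invariant $\epsilon$, defined in Section 2, which satisfies $\epsilon(B)\epsilon(B^{\rm op})=\det C_B$.

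Passing between two graphs through non-semisimple finite-dimensional algebras was suggested by [BD]. The resolution follows ideas of Auslander, Iyama [I] and Kuznetsov–Lunts [KL]. The use of almost invariant subspaces is modelled on the theory of ends of groups.

**Conventions.** Modules are right modules unless stated otherwise. In a semiorthogonal decomposition $\langle\mathcal C_1,\mathcal C_2\rangle$ we have $\operatorname{Hom}(\mathcal C_2,\mathcal C_1)=0$. For subspaces of a vector space, $X\lesssim Y$ means that $X\subset Y+U$ for some finite-dimensional $U$. A finite graph is *irreducible* if it is strongly connected, has an edge, and is not a single cycle.

## 2. A secondary invariant of noncommutative motives

A *saturated category* is a smooth, proper, idempotent complete, pretriangulated dg category over $k$. Saturated categories form a symmetric monoidal $(\infty,2)$-category. In it, $\mathcal C$ is dualizable with dual $\mathcal C^{\rm op}$, and every functor has both adjoints. We write $\mathbf k^n=\operatorname{Perf}(k^n)$.

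We use two standard tools.

**Motives** ([T2], [HSS, §5]). There is a universal symmetric monoidal additive invariant $\mathsf U$ of dg categories, with values in an $\infty$-category $\mathrm{Mot}$. For saturated $\mathcal C,\mathcal D$, the space of maps $\mathsf U\mathcal C\to\mathsf U\mathcal D$ is the $K$-theory space of $\operatorname{Fun}(\mathcal C,\mathcal D)$. Hochschild homology $HH$ factors through $\mathsf U$.

**Traces** ([HSS, §2]). In a symmetric monoidal $(\infty,2)$-category, a dualizable object $X$ has a dimension $\dim X=\operatorname{tr}(1_X)$. A morphism $f\colon X\to Y$ of dualizable objects with right adjoint $g$ induces
$$\dim f\colon\ \operatorname{tr}(1_X)\to\operatorname{tr}(gf)\simeq\operatorname{tr}(fg)\to\operatorname{tr}(1_Y).\tag{2.1}$$
This construction respects composition and is preserved by symmetric monoidal functors. For saturated categories it gives $HH(\mathcal C)$ and $HH(f)$. In $\mathrm{Mot}$ it applies to equivalences.

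Now let $f\colon\mathsf U\mathcal C\to\mathsf U\mathcal D$ be an equivalence, with $\mathcal C,\mathcal D$ saturated. Then $\dim f$ is a path in the space $K(k)$ from $HH(\mathcal C)$ to $HH(\mathcal D)$. The determinant identifies the fundamental groupoid of $K(k)$ with the groupoid of graded lines. So $\dim f$ gives an isomorphism
$$\det HH(\mathcal C)\to\det HH(\mathcal D).$$
The map $\det HH(f)$ is a second such isomorphism. Define $\epsilon(f)\in k^\times$ by
$$\det HH(f)=\epsilon(f)\cdot\dim f.$$
This scalar depends only on the homotopy class of $f$. It is multiplicative under composition and direct sums.

**Lemma 2.1.** *We have $\epsilon(f)=1$ in each of the following cases.*

1. *$f$ is induced by an equivalence of categories.*
2. *$f$ is an automorphism of $\mathsf U\mathbf k^n$.*
3. *$f$ is induced by the sum of the inclusions $\mathcal C_1\times\mathcal C_2\to\mathcal C$, for a semiorthogonal decomposition $\mathcal C=\langle\mathcal C_1,\mathcal C_2\rangle$ of saturated categories.*

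*Proof.* (1) The functor $\mathsf U$ preserves (2.1) for equivalences.

(2) Here $\epsilon$ is a character of $GL_n(\mathbb Z)$. After adding an identity block we may assume $n\geq3$. The group is generated by the elementary matrices, which are commutators, and by $\operatorname{diag}(-1,1,\dots,1)$. The latter is induced by the shift on the first factor, so (1) applies.

(3) Let $i_1,i_2$ be the inclusions. Put $g=(i_1^L,i_2^R)$, where the superscripts denote left and right adjoints. Then $gf\cong1$. The triangle
$$i_2i_2^R\to1_{\mathcal C}\to i_1i_1^L$$
gives a path from $fg$ to $1_{\mathcal C}$ in $K$-theory. After precomposition with $f$, it becomes the split triangle expressing $f$ as the sum of its two components. So this path satisfies the triangle identity and may be used as the counit in (2.1).

Consequently $\dim f$ is the isomorphism of determinant lines associated with the triangle of traces
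$$HH(\mathcal C_2)\to HH(\mathcal C)\to HH(\mathcal C_1).$$
By (2.1), its two maps are $HH(i_2)$ and $HH(i_1^L)$. The map $HH(i_1)$ splits this triangle, so the associated isomorphism is $\det HH(f)$. ∎

Say that a saturated category $\mathcal C$ has *unit type* if there is an equivalence $f\colon\mathsf U\mathbf k^n\to\mathsf U\mathcal C$. Put $\epsilon(\mathcal C)=\epsilon(f)$. By Lemma 2.1(2), this is independent of $f$.

**Corollary 2.2.** *Let $\mathcal C=\langle\mathcal C_1,\dots,\mathcal C_r\rangle$ be proper, with each $\mathcal C_i$ saturated of unit type. Then $\mathcal C$ is saturated of unit type, and $\epsilon(\mathcal C)=\prod\epsilon(\mathcal C_i)$. In particular, $\epsilon=1$ for a proper category with a full exceptional collection.*

*Proof.* The gluing bimodules are proper over smooth categories, hence perfect. So $\mathcal C$ is smooth [LS, Theorem 3.24]. Apply Lemma 2.1(3) inductively. ∎

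For an algebra $B$, write $\epsilon(B)=\epsilon(\operatorname{Perf}B)$.

**Proposition 2.3.** *Let $k$ be algebraically closed, and let $B$ be a finite-dimensional algebra of finite global dimension. Then $\operatorname{Perf}B$ has unit type, and in $k$ we have*
$$\epsilon(B)\,\epsilon(B^{\rm op})^{-1}=\det C_B=\epsilon(B)\,\epsilon(B^{\rm op}).$$
*In particular, $\epsilon(B)=\pm1$.*

*Proof.* We may assume that $B$ is basic, with primitive idempotents $e_1,\dots,e_n$ and simple left modules $S_i$. The algebra $B^e$ has finite global dimension, so $\operatorname{Perf}B$ is saturated.

Let $f\colon\mathbf k^n\to\operatorname{Perf}B$ be given by the modules $e_iB$, and let $g=(-\otimes^{\mathbf L}_BS_i)_i$. Then $gf\cong1$. The functor $fg$ is given by the bimodule $\bigoplus S_i\otimes e_iB$. This bimodule has the same composition factors as $B$, hence the same class in $K_0(B^e)$. So $\mathsf Uf$ is an equivalence. In particular, $HH(B)$ is concentrated in degree zero, with basis $[e_1],\dots,[e_n]$.

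*First identity.* In any symmetric monoidal $\infty$-category there is a canonical equivalence $\dim X^\vee\simeq\dim X$. It is natural for equivalences and is preserved by symmetric monoidal functors. For $\operatorname{Perf}B$ it is the usual identification
$$HH_0(B^{\rm op})=B/[B,B]=HH_0(B).$$
Naturality says that, under these identifications, $\dim(\mathsf Uf^\vee)\circ\dim(\mathsf Uf)=1$.

The dual functor $f^\vee\colon\operatorname{Perf}B^{\rm op}\to\mathbf k^n$ sends a left module $M$ to $(e_iM)_i$. So $HH(f^\vee)HH(f)$ is the Cartan matrix $(\dim e_iBe_j)$. Hence
$$\epsilon(\mathsf Uf^\vee)\,\epsilon(\mathsf Uf)=\det C_B.$$
Finally, $\epsilon(\mathsf Uf^\vee)=\epsilon(B^{\rm op})^{-1}$ by definition.

*Second identity.* The operation $\mathcal C\mapsto\mathcal C^{\rm op}$ is symmetric monoidal, is covariant on functors, and reverses natural transformations. On $\operatorname{End}(\mathbf k)=\operatorname{Perf}k$ it is linear duality. It therefore gives natural isomorphisms
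$$\operatorname{tr}(\Phi^{\rm op})\cong\operatorname{Hom}_k(\operatorname{tr}\Phi,k)$$
for endofunctors $\Phi$, compatible with cyclicity. Taking $\Phi=1$ gives a perfect pairing
$$\nu\colon HH(\mathcal C^{\rm op})\otimes HH(\mathcal C)\to k.$$

View objects $x,y$ of $\mathcal C$ as functors $\mathbf k\to\mathcal C$. Applying $\rm op$ to (2.1) shows that the $\nu$-transpose of $HH(x)$ is $HH((x^R)^{\rm op})$. Thus
$$\nu([y],[x])=HH\big((x^Ry)^{\rm op}\big)=\chi(\mathbf R\!\operatorname{Hom}(x,y)).$$
This is the noncommutative Riemann–Roch formula; compare [S]. In particular, $\nu$ is the standard pairing for $\mathbf k^n$. For $B$, its Gram determinant in the bases $HH(f^{\rm op})$ and $HH(f)$ is $\det C_B$.

By universality, $\rm op$ induces a symmetric monoidal autoequivalence of $\mathrm{Mot}$, which acts on $K(k)$ by duality and preserves (2.1). Choose a basis $\beta\colon k^n\to HH(B)$ with $\det\beta=\dim\mathsf Uf$. Applying this autoequivalence gives $\dim\mathsf Uf^{\rm op}=\det\beta'$, where $\beta'$ is the $\nu$-dual basis. The Gram determinant in the bases $\beta',\beta$ is 1. Comparing the two Gram determinants gives $\epsilon(B^{\rm op})\epsilon(B)=\det C_B$. ∎

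**Proof of Theorem C.** A $k$-linear derived equivalence gives an equivalence of the dg categories of perfect complexes. Hence $\epsilon(B)=\epsilon(B^{\rm op})$, and $\det C_B=1$ in $k$. The integer $\det C_B$ is $\pm1$, and the characteristic is not 2. ∎

## 3. Two graphs with the same algebra

Let $E$ be irreducible and $L=L(E)$. Let $R\subset L$ be the path algebra, $I$ its arrow ideal, and $K\cong R/I$ the span of the vertices. Write $R^*$ for the ghost path algebra and $I^*$ for its arrow ideal. An $R$-module is *torsion* if each element is killed by a power of $I$.

We recall some elementary facts; see [AAS], and [Be] for (L4).

**(L1)** For $a\in L$ and large $n$, we have $aI^n\subset R$ and $I^{*n}a\subset R^*$. Hence $aR\lesssim R$ and $R^*a\lesssim R^*$.

**(L2)** We have $I^nL=L$, since $1=\sum_{|w|=n}ww^*$. Conversely, a right ideal $N$ of $R$ with $NL=L$ contains a power of $I$. To see this, write $1=\sum n_ia_i$ with $n_i\in N$ and apply (L1) to the $a_i$.

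**(L3)** The space $\{a\in L: aI^n\subset R\}=\bigoplus_{|w|=n}Rw^*$ is a projective left $R$-module. So $L$ is flat as a left $R$-module, and
$$X\otimes_RL=\varinjlim\operatorname{Hom}_R(I^n,X).$$
This vanishes exactly when $X$ is torsion.

**(L4)** The algebra $R$ is left and right hereditary. Its projective modules are direct sums of modules $vR$ (on the left, $Rv$), with $v$ a vertex.

**(L5)** We have $R^*R=R^*+R$ and $R^*\cap R=K$.

**Lemma 3.1.** *For each $n$, the space $\{a\in L: aI^n\subset R,\ I^{*n}a\subset R^*\}$ is finite-dimensional.*

*Proof.* For paths $w,z$ of length $n$, the element $w^*az$ lies in $w^*R\cap R^*z$. So it lies in the finite-dimensional part of $R^*+R$ with degrees between $-n$ and $n$. Now use $a=\sum w(w^*az)z^*$. ∎

From now on suppose that also $L=L(F)$, for a second irreducible graph $F$. Let $S\subset L$ be its path algebra and $J$ its arrow ideal. No compatibility between the two presentations is assumed.

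**Lemma 3.2.** *For large $n$, we have $S\cap I^{*n}=0$.*

*Proof.* Let $v$ be a vertex of $E$ and $0\ne a\in Rv$. Then left multiplication by $a$ is injective on $vL$. Indeed, if $w$ is a path occurring in the lowest-degree part $a_0$ of $a$, then $w^*a_0$ is a nonzero multiple of $v$, and $L$ is graded. The same statement holds for $F$.

For each vertex $u$ of $F$, use (L1) and (L2) to choose a vertex $v_u$ of $E$ and an element $0\neq a_u\in uL\cap Rv_u$. Let $c$ bound the degrees of the $a_u$ in $R$.

Suppose $0\ne g\in S\cap I^{*n}$, and choose $u$ with $gu\neq0$. Let $R_m$ be the span of the paths of length $m$. For large $m$, left multiplication by $ga_u$ is an injection
$$v_uR_m\longrightarrow R_{\le m+c-n}.$$
Since $E$ is irreducible, its Perron eigenvalue satisfies $\lambda>1$. There is a constant $C$ with $\dim vR_m\ge C^{-1}\lambda^m$ and $\dim R_{\le m}\le C\lambda^m$ for all $v$ and $m$. Hence $\lambda^{n-c}\le C^2$, which bounds $n$. ∎

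**Proposition 3.3.** *For large $n$, we have $SI^n\subset R$ and $RJ^n\subset S$.*

*Proof.* By (L1) for $F$, there is a finite-dimensional space $U$ with $e^*S\subset S+U$ for every edge $e$ of $E$. By (L1) and Lemma 3.2, the space
$$U_1=S\cap(R^*+R^*U)$$
is finite-dimensional.

Let $x\in S$. For words $w$ in the edges of $E$, choose $x_w\in S$ recursively so that $x_\varnothing=x$ and $e^*x_w-x_{we}\in U$. Using $1=\sum ee^*$, induction gives
$$x\in\sum_{|w|=m}wx_w+RU,\qquad x_w\in w^*x+R^*U.$$
For large $m$, we have $w^*x\in R^*$ for all $w$ of length $m$. Then $x_w\in U_1$. Therefore $S\subset R(U+U_1)$, and (L1) gives the first inclusion. The second follows by exchanging $E$ and $F$. ∎

Fix such an $n$ and put
$$P=RJ^n\subset S,\qquad Q=SI^n\subset R.$$
Then $P$ is an $R$-$S$-bimodule and $Q$ is an $S$-$R$-bimodule. Also $PQ\subset SQ\subset R$ and $QP\subset RP\subset S$.

**Lemma 3.4.** *The bimodules $P$ and $Q$ are finitely generated projective on each side. The ideals $PQ\subset R$ and $QP\subset S$ have finite codimension.*

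*Proof.* We have $PL=QL=L$, so the last assertion follows from (L2). The right ideal $P$ of $S$ contains $J^n$, so it is finitely generated and projective.

As a left $R$-module, $P\subset S$ lies in the projective module of (L3). By (L4), it is a direct sum of modules $Rv$. The right ideal $IP$ of $S$ satisfies $IPL=L$, so $P/IP$ is finite-dimensional by (L2). The direct sum is therefore finite. The argument for $Q$ is symmetric. ∎

## 4. A common resolution

In this section $k$ is algebraically closed. Consider the algebra
$$\Lambda=\begin{pmatrix}R&P\\Q&S\end{pmatrix}\subset M_2(L),$$
with diagonal idempotents $p$ and $q$. Since $R/Q$ and $S/P$ are torsion, we have $\Lambda p\otimes_RL=L^2=\Lambda q\otimes_SL$. So every $\Lambda$-module $W$ satisfies
$$W_L:=W\otimes_\Lambda L^2=Wp\otimes_RL=Wq\otimes_SL.\tag{4.1}$$

Call $W$ a *lattice* if $Wp$ is finitely generated projective over $R$ and $Wq$ is finitely generated projective over $S$. In that case $Wp$ and $Wq$ embed in $W_L$ with torsion quotients. Morphisms of lattices are exactly the $L$-linear maps that preserve both components.

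By Lemma 3.4, $p\Lambda$ and $q\Lambda$ are lattices. Lattices are closed under extensions and under kernels of surjections. In particular, they are finitely presented.

**Lemma 4.1.** *Let $W$ be a lattice.*

1. *The map $Wp\otimes_Rp\Lambda\to W$ is injective, and its cokernel $\overline W$ is finite-dimensional.*
2. *The left $R$-module $\operatorname{Hom}_\Lambda(W,p\Lambda)$ is finitely generated projective, and $\operatorname{Ext}^1_\Lambda(W,p\Lambda)$ is finitely generated.*

*The same statements hold with $q,S$ in place of $p,R$.*

*Proof.* (1) This map of lattices becomes an isomorphism under $(-)_L$, so it is injective. Its cokernel is finitely generated over the finite-dimensional algebra $\overline\Lambda=\Lambda/\Lambda p\Lambda=S/QP$.

(2) A finite presentation of $W$ exhibits $\operatorname{Hom}(W,p\Lambda)$ as the kernel of a map between finitely generated projective left $R$-modules. Since $R$ is hereditary, this kernel is a direct summand. The module $\operatorname{Ext}^1(W,p\Lambda)$ is a quotient of $\operatorname{Hom}(\Omega W,p\Lambda)$, and the syzygy $\Omega W$ is a lattice. ∎

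We use the following theorem of Iyama [I]. Let $N_0$ be a finite-dimensional module over a finite-dimensional algebra, and put $N_{i+1}=\operatorname{rad}(\operatorname{End}N_i)\,N_i$. Then $N_i=0$ for large $i$, and $\operatorname{End}(\bigoplus N_i)$ is quasi-hereditary.

Apply this to $N_0=\overline\Lambda$, and put $H=\operatorname{End}(\bigoplus N_i)$. The standard modules form a full exceptional collection in $\operatorname{Perf}H$. Hence
$$\det C_H=1,\qquad\epsilon(H)=1.$$

Put $W_0=q\Lambda$. For $i\geq1$ with $N_i\ne0$, let $W_i'\subset q\Lambda$ be the preimage of $N_i$. It is a lattice, because its components are $Q$ and a right ideal of $S$ containing $QP$. By Lemma 4.1(2), there is a universal extension
$$0\to(p\Lambda)^{m_i}\to W_i\to W_i'\to0$$
with $\operatorname{Ext}^1(W_i,p\Lambda)=0$. Then $W_i$ is a lattice and $\overline W_i=N_i$. Define
$$G=p\Lambda\oplus\bigoplus_{i\ge0}W_i,\qquad\Gamma=\operatorname{End}_\Lambda(G)\ \subset\ \mathbb L=\operatorname{End}_L(G_L).$$
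We also write $p,q\in\Gamma$ for the projections onto the summands $p\Lambda$ and $W_0$. Thus $(p+q)\Gamma(p+q)=\Lambda$.

By (L4), we may choose coordinates in which
$$\mathbb L=\pi M_N(L)\pi,\qquad\pi=\operatorname{diag}(1,1,v_3,\dots,v_N),\qquad p=\mathsf e_{11},\quad q=\mathsf e_{22}.$$
Here the $v_i$ are vertices of $E$, the $\mathsf e_{ij}$ are matrix units, and $\Lambda$ sits in the upper left corner in the given way.

**Proposition 4.2.**

1. *The modules $\Gamma p$ and $p\Gamma$ are finitely generated projective over $R$, and $\Gamma p\otimes_Rp\Gamma\cong\Gamma p\Gamma$. The same holds for $q$ and $S$.*
2. *We have $\Gamma/\Gamma p\Gamma\cong H$, and $B:=\Gamma/\Gamma q\Gamma$ is finite-dimensional.*
3. *For every $a\in\mathbb L$, we have $a\Gamma\lesssim\Gamma$.*
4. *There is an $n$ such that $xI^n\subset R$ for every matrix entry $x$ of every element of $\Gamma$.*
5. *The inclusions of $\Gamma p\Gamma$ and $\Gamma q\Gamma$ in $\Gamma$ become isomorphisms under $-\otimes_\Gamma\mathbb L$.*

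*Proof.* (1) and (2). We have $\Gamma p=Gp$ and $p\Gamma=\operatorname{Hom}(G,p\Lambda)$, so Lemma 4.1 gives the projectivity. Applying $\operatorname{Hom}(G,-)$ to the sequence of Lemma 4.1(1) gives an exact sequence
$$0\to\Gamma p\otimes_Rp\Gamma\to\Gamma\to\operatorname{End}(\overline G)=H.$$
The last map is onto because $\operatorname{Ext}^1(G,p\Lambda)=0$. The corresponding sequence for $q$ embeds $B$ in a finite-dimensional algebra.

(3) The components $Gp\cap a^{-1}(Gp)$ and $Gq\cap a^{-1}(Gq)$ define a $\Lambda$-submodule $G_0\subset G$. It has finite codimension, because finitely generated torsion modules are finite-dimensional. So $\operatorname{Hom}(G,G_0)$ has finite codimension in $\Gamma$, and $a\operatorname{Hom}(G,G_0)\subset\Gamma$.

(4) Choose $n_1$ so that each column of $\pi$, multiplied on the right by $I^{n_1}$, lies in $Gp$. Choose $n_2$ with $Gp\cdot I^{n_2}\subset R^N$. Since $\Gamma$ preserves $Gp$, we may take $n=n_1+n_2$.

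(5) We have $\Gamma p\otimes_Rp\mathbb L=G_L\otimes_Lp\mathbb L=\mathbb L$, and likewise for $q$. ∎

By (1), $\Gamma p\Gamma$ is a summand of a finite sum of copies of $p\Gamma$. So $H$ is a perfect $\Gamma$-module, with $\mathbf R\!\operatorname{Hom}(p\Gamma,H)=0$ and $\mathbf R\!\operatorname{End}_\Gamma(H)=H$. The same holds for $q$ and $B$. Hence
$$\operatorname{Perf}\Gamma=\langle\operatorname{Perf}H,\operatorname{Perf}R\rangle=\langle\operatorname{Perf}B,\operatorname{Perf}S\rangle,\tag{4.2}$$
where the second components are generated by $p\Gamma$ and $q\Gamma$.

**Proposition 4.3.** *The algebra $B$ has finite global dimension, and $d(F)=\det C_B\cdot d(E)$.*

*Proof.* Let $Z$ be a finite-dimensional $\Gamma$-module. The finite-dimensional $R$-module $Zp$ is perfect. So $Zp\otimes_Rp\Gamma$ is finite-dimensional and perfect. The kernel and cokernel of its map to $Z$ are finite-dimensional $H$-modules. These are perfect over $H$, hence over $\Gamma$. Thus $Z$ is perfect.

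If $Z$ is a $B$-module, then $Z=Z\otimes^{\mathbf L}_\Gamma B$ by Proposition 4.2(1). So $Z$ is perfect over $B$, which proves the first claim.

Let $\mathcal N$ be the category of finite-dimensional $\Gamma$-modules $Z$ with $Zp$ torsion. By (4.1), it is equivalent to require that $Zq$ be torsion. Let $\chi$ be the Euler form of $\Gamma$ on $K_0(\mathcal N)$.

Write $K_v=vR/vI$. The simple objects of $\mathcal N$ are the simple $H$-modules together with, for each vertex $v$, one module $Z_v$ with $Z_vp=K_v$. The module $K_v\otimes_Rp\Gamma$ has $Z_v$ as a composition factor once, and its other composition factors are $H$-modules. So these modules and the simple $H$-modules form a basis of $K_0(\mathcal N)$.

We have
$$\chi(K_v\otimes_Rp\Gamma,Z)=\chi_R(K_v,Zp).$$
The Gram matrix of $\chi$ in this basis is therefore block triangular. Its diagonal blocks are $1-A_E$ and the Euler matrix of the simple $H$-modules. Its determinant is $d(E)/\det C_H=d(E)$.

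The same computation with $q$ gives $d(F)/\det C_B$. The determinant of an integral bilinear form does not depend on the basis. ∎

## 5. Gluing the two ends

Keep the notation of Section 4. Assume in addition that there is an anti-automorphism $*$ of $L$, semilinear over an automorphism $\sigma$ of $k$, which fixes the vertices and exchanges edges with ghost edges **for both graphs**. We do not assume $\sigma^2=1$.

**Theorem 5.1.** *Under this assumption, $\det C_B=1$ in $k$.*

Extend $*$ to $\mathbb L$ by conjugate transposition. It fixes $p$ and $q$. The algebra $\Gamma^*\subset\mathbb L$ has the mirror images of the properties in Proposition 4.2. Denote its quotients by the ideals generated by $p$ and by $q$ by $H^*$ and $B^*$.

### The gluing bimodule

Fix an integer $\ell$. Let $b$ run over the elements $w^*\mathsf e_{1i}\in p\mathbb L$, where $1\le i\le N$ and $w$ is a path of length $\ell$ in $E$ with $\pi_{ii}w=w$. These elements satisfy
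$$\sum_bb^*b=1,\qquad b\,b'^*=\delta_{b,b'}\,r(w)p.\tag{5.1}$$
Let $\mathcal M\subset\mathbb L$ be the $\Gamma^*$-$\Gamma$-bimodule generated by $p$, $q$, and all the $b$ and $b^*$.

**Lemma 5.2.** *For large $\ell$:*

1. *$p\mathcal Mp=R^*R$ and $q\mathcal Mq=S^*S$;*
2. *$\mathcal M\subset U\Gamma+\Gamma^*U$ for some finite-dimensional $U\subset\mathbb L$.*

*Proof.* (1) The generators $p$ and $q$ contribute $R^*R+Q^*Q=R^*R$ to the first corner and $P^*P+S^*S=S^*S$ to the second. We check that the other generators add nothing.

By Proposition 4.2(1), the sets of $(i,1)$-entries and $(i,2)$-entries of $\Gamma$ have the form $U_iR$ and $U_i'S$, with $U_i$ and $U_i'$ finite-dimensional. So $b=w^*\mathsf e_{1i}$ contributes
$$R^*w^*U_iR\qquad\text{and}\qquad(wP)^*U_i'S.$$
The first lies in $R^*R$ for large $\ell$, by (L1).

For the second, choose $m$ with $J^{*m}U_i'\subset S^*$ for all $i$. By (L2), the right ideal $J^mQ$ of $R$ contains $I^\ell$ for large $\ell$. Then $wP\subset J^mQP\subset J^m$, so the second contribution lies in $S^*S$.

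The contributions of $b^*$ are the images of these two spaces under $*$, which preserves $R^*R$ and $S^*S$.

(2) Write $p\Gamma=RU_0$ with $U_0\subset p\Gamma$ finite-dimensional. By (L5),
$$\Gamma^*p\Gamma=U_0^*(R^*+R)U_0\subset\Gamma^*U_0+U_0^*\Gamma.$$
The same argument applies to $q$. By Proposition 4.2(3), $b\Gamma\lesssim p\Gamma$ and $\Gamma^*b^*\lesssim\Gamma^*p$. This handles the remaining generators. ∎

Fix such an $\ell$ and define
$$\mathbb T=\begin{pmatrix}\Gamma^*&\mathcal M\\0&\Gamma\end{pmatrix}\subset M_2(\mathbb L),\qquad
\mathcal X=\ker\big(\operatorname{Perf}\mathbb T\to\operatorname{Perf}M_2(\mathbb L)\big),$$
where the functor is derived extension of scalars. Similarly, put
$$\mathbb T_E=\begin{pmatrix}R^*&R^*R\\0&R\end{pmatrix},\qquad
\mathcal X_E=\ker\big(\operatorname{Perf}\mathbb T_E\to\operatorname{Perf}M_2(L)\big),$$
and define $\mathbb T_F$ and $\mathcal X_F$ using $S$. By Lemma 5.2(1), $\mathbb T_E$ and $\mathbb T_F$ are the corners of $\mathbb T$ at $\operatorname{diag}(p,p)$ and $\operatorname{diag}(q,q)$.

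### Two decompositions

**Lemma 5.3.** *There are semiorthogonal decompositions*
$$\mathcal X=\langle\operatorname{Perf}H,\ \mathcal X_E,\ \operatorname{Perf}H^*\rangle=\langle\operatorname{Perf}B,\ \mathcal X_F,\ \operatorname{Perf}B^*\rangle.$$

*Proof.* The two rows of $\mathbb T$ give $\operatorname{Perf}\mathbb T=\langle\operatorname{Perf}\Gamma,\operatorname{Perf}\Gamma^*\rangle$.

Applying $*$ to the matrices in a complex of projective modules gives a semilinear anti-equivalence $\operatorname{Perf}\Gamma\to\operatorname{Perf}\Gamma^*$. It turns (4.2) into
$$\operatorname{Perf}\Gamma^*=\langle\operatorname{Perf}R^*,\operatorname{Perf}H^*\rangle.$$
Here the last component is generated by the cone of $j^*$, where $j\colon\Gamma p\Gamma\to\Gamma$ is the inclusion.

The adjacent components $\operatorname{Perf}R$ and $\operatorname{Perf}R^*$ together generate $\operatorname{Perf}\mathbb T_E$. So
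$$\operatorname{Perf}\mathbb T=\langle\operatorname{Perf}H,\operatorname{Perf}\mathbb T_E,\operatorname{Perf}H^*\rangle.$$
By Proposition 4.2(5), both $j$ and $j^*$ become invertible over $\mathbb L$. So the outer components lie in $\mathcal X$. An object therefore lies in $\mathcal X$ exactly when its middle component lies in $\mathcal X_E$. The argument for $F$ is the same. ∎

Let $x$ and $x'$ be idempotent matrices over $\Gamma$ and $\Gamma^*$ respectively. They define projective $\mathbb T$-modules, and a matrix $m=x'mx$ over $\mathcal M$ defines a map from the first to the second. We call the cone of this map a *bundle* if there is a matrix $m^{-1}$ over $\mathbb L$ with $m^{-1}m=x$ and $mm^{-1}=x'$. Bundles lie in $\mathcal X$.

For bundles $Y=(x,x',m)$ and $Y_1=(x_1,x_1',m_1)$, the complex $\mathbf R\!\operatorname{Hom}(Y,Y_1)$ is
$$x_1\Gamma x\ \oplus\ x_1'\Gamma^*x'\longrightarrow x_1'\mathcal Mx,\qquad(g,g')\mapsto m_1g-g'm,\tag{5.2}$$
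in degrees 0 and 1. In this formula we pad all matrices with zeros to a common size, and $\Gamma,\Gamma^*,\mathcal M$ stand for the matrices of that size.

**Lemma 5.4.** *The categories $\mathcal X_E$ and $\mathcal X_F$ have full exceptional collections consisting of bundles.*

*Proof.* Work over $\mathbb T_E$. Let $O$ be the cone of the map from the projective $R$ to the projective $R^*$ given by $1\in R^*R$. Let $O'$ be the cone of its restriction to $I\subset R$. Both are bundles. We compute with (5.2) and (L5).

- $\mathbf R\!\operatorname{Hom}(O,O)$ is $R\oplus R^*\to R^*R$. This map is onto, with kernel $K$.
- $\mathbf R\!\operatorname{Hom}(O,O')$ is $I\oplus R^*\to R^*R$. This map is bijective.
- After cancelling $\operatorname{End}_R(I)$, the complex $\mathbf R\!\operatorname{Hom}(O',O')$ becomes
$$R^*\to\operatorname{Hom}_R(I,R^*R/I)\cong\bigoplus_eR^*r(e),\qquad a\mapsto(ae\bmod I)_e.$$
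This map is onto, with kernel $K$.

So the vertex summands of $O'$, followed by those of $O$, form an exceptional collection.

To see that it is full, let $Y\in D(\mathbb T_E)$ be any complex killed by extension of scalars to $M_2(L)$. Let $Y_1\in D(R^*)$ and $Y_2\in D(R)$ be its components at the two diagonal idempotents. Since $R^*R\otimes_RL=L$, the hypothesis says that $Y_2\otimes_RL=0$.

Suppose $\mathbf R\!\operatorname{Hom}(O\oplus O',Y)=0$. The cone of $O'\to O$ is a shift of $R/I$, so $\mathbf R\!\operatorname{Hom}_R(R/I,Y_2)=0$. Hence $Y_2\simeq\operatorname{Hom}_R(I^n,Y_2)$ for all $n$. By (L3), $Y_2\simeq Y_2\otimes_RL=0$. Then $Y_1\simeq\mathbf R\!\operatorname{Hom}(O,Y)=0$.

Thus $O\oplus O'$ is a compact generator of the kernel of $D(\mathbb T_E)\to D(M_2(L))$. Every compact object of that kernel lies in the thick subcategory it generates [N]. This applies to all objects of $\mathcal X_E$. The proof for $F$ is the same. ∎

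**Lemma 5.5.** *The category $\mathcal X$ is proper.*

*Proof.* We first show that bundles generate $\mathcal X$. They generate $\mathcal X_E$ by Lemma 5.4. By (5.1), the column $m=(b)_b$ defines a bundle with source $\Gamma$. The composite $mj$ defines another bundle. By the octahedral axiom, $H=\operatorname{cone}(j)$ lies in the subcategory generated by these two. Likewise, $m^*$ and $j^*m^*$ define bundles, and $\operatorname{cone}(j^*)$ lies in the subcategory they generate. By Lemma 5.3, bundles generate $\mathcal X$.

It remains to show that (5.2) has finite-dimensional kernel and cokernel.

An element $(g,g')$ of the kernel is determined by the matrix $m_1g=g'm$. By Proposition 4.2(4), its mirror image, and (L1), all entries $a$ of this matrix satisfy $aI^n\subset R$ and $I^{*n}a\subset R^*$, with $n$ independent of $(g,g')$. So the kernel is finite-dimensional by Lemma 3.1.

By Lemma 5.2(2), the target of (5.2) is contained in a finite sum of spaces $x_1'u\Gamma x$ and $x_1'\Gamma^*ux$, with $u$ a matrix over $\mathbb L$. Proposition 4.2(3) and its mirror image give
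$$x_1'u\Gamma x=m_1(m_1^{-1}u)\Gamma x\lesssim m_1\Gamma x,$$
$$x_1'\Gamma^*ux=x_1'\Gamma^*(um^{-1})m\lesssim x_1'\Gamma^*m.$$
The two spaces on the right lie in the image of (5.2). So the cokernel is finite-dimensional. ∎

**Proof of Theorem 5.1.** By Lemmas 5.3–5.5, Corollary 2.2 applies to both decompositions of $\mathcal X$, and $\epsilon(\mathcal X_E)=\epsilon(\mathcal X_F)=1$. Therefore
$$\epsilon(B)\,\epsilon(B^*)=\epsilon(\mathcal X)=\epsilon(H)\,\epsilon(H^*)=1,$$
since $H$ and $H^*$ are quasi-hereditary.

The algebra $B^*$ is obtained from $B^{\rm op}$ by twisting the scalars by $\sigma$. By transport of structure, $\epsilon(B^*)=\sigma(\epsilon(B^{\rm op}))$. This equals $\epsilon(B^{\rm op})$, because that number is $\pm1$. Proposition 2.3 now gives
$$\det C_B=\epsilon(B)\,\epsilon(B^{\rm op})=1\quad\text{in }k.\qquad∎$$

## 6. Proofs of Theorems A and B

For irreducible $E$, the groups $H_0(\mathcal G_E)$ and $K_0(L(E))$ both equal $\operatorname{coker}(1-A_E^t)$, with the same unit class. We use three published results.

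**(a)** Matui [M, Theorem 6.2]. Let $E_1,E_2$ be irreducible with $d(E_1)=d(E_2)$, and let $Y_i$ be nonempty clopen subsets of their infinite path spaces. If an isomorphism $H_0(\mathcal G_{E_1})\cong H_0(\mathcal G_{E_2})$ sends $[Y_1]$ to $[Y_2]$, then $\mathcal G_{E_1}|_{Y_1}\cong\mathcal G_{E_2}|_{Y_2}$.

**(b)** Matsumoto–Matui [MM, Lemma 3.7]. Given an irreducible graph and an element $u$ of its group $H_0$, there is an irreducible graph with the same $H_0$, the same $d$, and unit class $u$.

**(c)** The ∗-algebra $L(E)$ is the Steinberg algebra of $\mathcal G_E$ [CS]. So isomorphic groupoids give ∗-isomorphic algebras.

**Reduction to irreducible graphs.** Suppose $L(E)$ is purely infinite simple. Then $E$ has no sinks, and all its cycles lie in one irreducible component $E_0$, which no edge leaves [AAS]. The rest of the graph is acyclic, so $d(E)=d(E_0)$.

Let $\mu_1,\dots,\mu_t$ be the paths, including trivial ones, that meet $E_0$ exactly in their last vertex. Choose paths $\nu_i$ in $E_0$ with $r(\nu_i)=r(\mu_i)$, none a prefix of another. Replacing the prefix $\mu_i$ by $\nu_i$ identifies $\mathcal G_E$ with the restriction of $\mathcal G_{E_0}$ to a clopen set. By (a) and (b), $\mathcal G_E\cong\mathcal G_{E_1}$ for an irreducible graph $E_1$ with $d(E_1)=d(E)$. By (c), we may assume in both theorems that $E$ and $F$ are irreducible.

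**Proof of Theorem A.** The implication (2)⇒(3) is (a), and (3)⇒(1) is (c).

Assume (1). The pointed $K_0$-groups are then isomorphic. Identify $L(E)$ with $L(F)$, extend scalars to $\bar k$, and extend the involution of $k$ to an automorphism $\sigma$ of $\bar k$. We are now in the setting of Section 5.

By Theorem 5.1, the integer $\det C_B=\pm1$ equals 1 in $\bar k$. The characteristic is not 2, so $\det C_B=1$. Proposition 4.3 gives $d(E)=d(F)$. ∎

**Proof of Theorem B.** By (b) and the Morita equivalence theorem of [ALPS], we may assume that both unit classes are zero. Then $L(F)\cong\operatorname{End}(X)$ for a nonzero finitely generated projective $L(E)$-module $X$ with $[X]=0=[L(E)]$.

Over a purely infinite simple ring, nonzero finitely generated projective modules are determined by their classes in $K_0$ [AGP]. So $L(F)\cong L(E)$. Extend scalars to $\bar k$ and apply Proposition 4.3. ∎

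## 7. Proof of Theorem D

Let $L=L_2$, with edges $e_1,e_2$ and path algebra $R$. The monomials $zw^*$ in which $z$ and $w$ do not both end in $e_1$ form a basis of $L$ [AAS]. Let $\Pi$ be the projection onto $R$ along the basis elements with $w$ nontrivial.

Let $L$ act on itself by left multiplication. Each of the four generators commutes with $\Pi$ on all but finitely many basis elements. So $[\Pi,a]$ has finite rank for every $a\in L$.

Suppose $L_2\otimes C\subset L$, with unit $u$. Let $x_i,y_i$ be the generators of the first factor, so that
$$y_ix_j=\delta_{ij}u,\qquad x_1y_1+x_2y_2=u.$$
For $c\in C$, put $T=u[\Pi,c]u=[u\Pi u,c]$. Since $c$ commutes with $x_i$, the Jacobi identity gives
$$[x_i,T]=\big[[x_i,u\Pi u],c\big].$$
The rank of this operator is bounded independently of $c$. The same is therefore true of
$$\sum_ix_iTy_i-T=\sum_i[x_i,T]\,y_i.$$

Under the isomorphism $uL\cong uL\oplus uL$, the operator $\sum x_iTy_i$ corresponds to $T\oplus T$. So its rank is $2\operatorname{rank}T$. It follows that $\operatorname{rank}T$ is bounded independently of $c$. Since
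$$[\Pi,c]=[\Pi,u]c+T+c[\Pi,u],$$
there is an $n$ with $\operatorname{rank}[\Pi,c]\le n$ for all $c\in C$.

The torsion module $(cR+R)/R$ thus has dimension at most $n$. Hence $cI^n\subset R$ for all $c\in C$. Now apply the same argument to the image of $L_2\otimes C$ under the $k$-linear involution of $L$. After increasing $n$, we also get $I^{*n}c\subset R^*$ for all $c\in C$. By Lemma 3.1, $\dim C<\infty$.

Finally, $L_2$ is central simple, so $L_2\otimes L_2$ is simple. A nonzero homomorphism from it to $L_2$ would be an embedding, which is impossible. ∎

## References

[AALP] G. Abrams, P. N. Ánh, A. Louly, E. Pardo, *The classification question for Leavitt path algebras*, J. Algebra 320 (2008).

[AAS] G. Abrams, P. Ara, M. Siles Molina, *Leavitt Path Algebras*, Lecture Notes in Math. 2191, Springer, 2017.

[ABC] P. Ara, M. Brustenga, G. Cortiñas, *K-theory of Leavitt path algebras*, Münster J. Math. 2 (2009).

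[AC] P. Ara, G. Cortiñas, *Tensor products of Leavitt path algebras*, Proc. Amer. Math. Soc. 141 (2013); arXiv:1108.0352.

[AGP] P. Ara, K. Goodearl, E. Pardo, *$K_0$ of purely infinite simple regular rings*, K-Theory 26 (2002).

[ALPS] G. Abrams, A. Louly, E. Pardo, C. Smith, *Flow invariants in the classification of Leavitt path algebras*, J. Algebra 333 (2011).

[BD] B. Bilich, A. Dor-On, *Graded classification of Leavitt path algebras in terms of strong shift equivalence*, arXiv:2609.11834.

[Be] G. Bergman, *Modules over coproducts of rings*, Trans. Amer. Math. Soc. 200 (1974).

[BS] N. Brownlowe, A. Sørensen, *$L_{2,\mathbb Z}\otimes L_{2,\mathbb Z}$ does not embed in $L_{2,\mathbb Z}$*, arXiv:1603.03618.

[Ca] T. M. Carlsen, *∗-isomorphism of Leavitt path algebras over $\mathbb Z$*, Adv. Math. 324 (2018).

[CH] G. Cortiñas, R. Hazrat, *Classification conjectures for Leavitt path algebras*, arXiv:2401.04262.

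[CM] G. Cortiñas, D. Montero, *Homotopy classification of Leavitt path algebras*, Adv. Math. 362 (2020).

[CS] L. O. Clark, A. Sims, *Equivalent groupoids have Morita equivalent Steinberg algebras*, J. Pure Appl. Algebra 219 (2015).

[En] H. Enomoto, *The Cartan determinant conjecture for representation-finite algebras*, arXiv:2608.23132.

[HSS] M. Hoyois, S. Scherotzke, N. Sibilla, *Higher traces, noncommutative motives, and the categorified Chern character*, Adv. Math. 309 (2017).

[I] O. Iyama, *Finiteness of representation dimension*, Proc. Amer. Math. Soc. 131 (2003).

[JS] R. Johansen, A. Sørensen, *The Cuntz splice does not preserve ∗-isomorphism of Leavitt path algebras over $\mathbb Z$*, J. Pure Appl. Algebra 220 (2016).

[KL] A. Kuznetsov, V. Lunts, *Categorical resolutions of irrational singularities*, Int. Math. Res. Not. (2015).

[KX] S. König, C. Xi, *When is a cellular algebra quasi-hereditary?*, Math. Ann. 315 (1999).

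[LS] V. Lunts, O. Schnürer, *Smoothness of equivariant derived categories*, Proc. London Math. Soc. 108 (2014).

[LSZ] Y. Liu, Y. Shen, Z. Zhang, *Cartan determinants in algebraic geometry*, arXiv:2609.29598.

[M] H. Matui, *Topological full groups of one-sided shifts of finite type*, J. Reine Angew. Math. 705 (2015).

[MM] K. Matsumoto, H. Matui, *Continuous orbit equivalence of topological Markov shifts and Cuntz–Krieger algebras*, Kyoto J. Math. 54 (2014).

[N] A. Neeman, *The connection between the K-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel*, Ann. Sci. École Norm. Sup. 25 (1992).

[R] M. Rørdam, *Classification of Cuntz–Krieger algebras*, K-Theory 9 (1995).

[S] D. Shklyarov, *Hirzebruch–Riemann–Roch-type formula for DG algebras*, Proc. London Math. Soc. 106 (2013).

[T1] G. Tabuada, *$\mathbb A^1$-homotopy invariants of corner skew Laurent polynomial algebras*, arXiv preprint, March 2016.

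[T2] G. Tabuada, *Noncommutative Motives*, Univ. Lecture Ser. 63, Amer. Math. Soc., 2015.

[W] G. Wilson, *The Cartan map on categories of graded modules*, J. Algebra 85 (1983).

[Z] D. Zacharia, *On the Cartan matrix of an Artin algebra of global dimension two*, J. Algebra 82 (1983).
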